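\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{subsection}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FK}{\mathfrak{K}}
\newcommand{\Cat}{\mathbf{Cat}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\vm}{{\vec\mu}}
\newcommand{\vy}{{\vec y}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Id}{Id}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\begin{document}

\title[tensor products of 2-representations]
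{Tensor products of 2-representations of quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an associative tensor product of 2-representations for every symmetrizable quantum Kac--Moody algebra. It is defined on all 2-representations of the Borel part and lifts the comultiplication. It preserves integrability when the weights are bounded above and the dots are nilpotent. On the categorified simple modules it returns Webster's tensor product categories. The construction rests on an operad of quiver Hecke diagrams whose strands cross a system of bars in one direction only.
\end{abstract}

\section*{Introduction}

\subsection{}

Let $U$ be a symmetrizable quantum Kac--Moody algebra. Tensor products of highest weight integrable $U$-modules were categorified by Zheng \cite{Zh08} for symmetric $U$, using micro-local perverse sheaves on quiver varieties, and by Webster \cite{We17} in general, using diagrams. In both works the category is built in one piece from a list of highest weights. It does not come from an operation on the categories attached to the factors. In this paper we construct such an operation.

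By a Borel 2-representation we mean a stable category with a weight decomposition and an action of the quiver Hecke category. It is admissible if it is compactly generated in a way compatible with the action, its weights are bounded above and its dots are nilpotent. It is integrable if, in addition, the action extends to the Kac--Moody 2-category. (See \ref{sec:2rep}.) We obtain the following.

\begin{enumerate}
\item
A tensor product $V\otimes W$ of Borel 2-representations, with a unit and with associativity equivalences satisfying the pentagon axiom (Theorem \ref{thm:monoidal}).
\item
For admissible $V,W$, a semiorthogonal decomposition of $V\otimes W$ into the categories $V_\mu\boxtimes W_\nu$, on which $F_i$ acts by $F_i\otimes K_i^{-1}+1\otimes F_i$ (Theorem \ref{thm:K}).
\item
A proof that $V\otimes W$ is integrable whenever $V$ and $W$ are (Theorem \ref{thm:int}).
\item
An equivalence, after forgetting gradings, between a tensor product of categorified simple modules and the derived category of Webster's algebra (Theorem \ref{thm:web}).
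\end{enumerate}

We formulate coherence only as far as the pentagon, and we do not construct a braiding.

\subsection{}

The problem goes back to the Hopf categories of Crane and Frenkel \cite{CF94}. It became precise with the definition of 2-representations in \cite{CR08,KL10,Ro08}. Rouquier proposed to define the tensor product on pairs $(m,\pi)$, where $\pi$ compares the actions of a generator on the two factors, and to let the generator act by the cone of $\pi$. He announced a construction along these lines in the $A_\infty$ setting. The cone in Theorem \ref{thm:K} is the one he predicted.

Manion and Rouquier \cite{MR20}, following Douglas and Manolescu \cite{DM14}, carried out the construction for the positive half of $gl(1|1)$. For $sl_2$, McMillan \cite{Mc22,Mc23} constructed the product of the categorified two-dimensional module with a second 2-representation. Losev and Webster \cite{LW15} characterized tensor products of categorified simple modules by axioms, and we use their theorem for (4). Brundan, Savage and Webster \cite{BSW23} defined a comultiplication of Heisenberg categories after inverting differences of dots. We know of no published construction for a general Kac--Moody algebra, and of no general proof of (3).

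\subsection{}

The difficulty is that cones are not functorial, so that the quiver Hecke relations on an iterated cone require an infinite system of homotopies. We avoid writing them down in the following way.

First we treat the universal case, in which the factors are free. The $n$-fold product is then the derived category of an ordinary algebra. Its diagrams are those of \cite{We17}, except that the red lines carry arbitrary weights and may be crossed only from right to left. This category has $n$ input actions and one output action, all by exact functors. More generally, one such category can be inserted into another by a subquotient of the quiver Hecke algebra. The resulting modules are cyclic, which makes all coherence conditions automatic. The general tensor product follows by base change.

Next, associativity is reduced to the fact that induction on one side is coinduction on the other. For quiver Hecke algebras this is due to Lauda and Vazirani \cite{LV11}.

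Finally, we express the $sl_2$ relations as one condition, uniform in the weight, on a functor $\FK_i$: it must be a monic lattice in a space of Laurent polynomials. This is modelled on the exact sequences of Kang and Kashiwara \cite{KK12} and on the bubble generating functions of \cite{BSW23}. Associativity shows that $\FK_i$ is group-like, and a product of monic lattices is monic.

\subsection{}

Section \ref{sec:pre} fixes notation and recalls the facts we use. In Section \ref{sec:operad} we construct the operad and the tensor product. Integrability is studied in Section \ref{sec:tensor}. The main theorems are collected in \ref{sec:main}, and the comparison with Webster's algebras occupies the last subsection.

\tableofcontents

\section{Preliminaries}\label{sec:pre}

\subsection{Quiver Hecke algebras}

\subsubsection{}

Fix a field $\kk$ and a symmetrizable generalized Cartan matrix $(a_{ij})_{i,j\in I}$ with symmetrizers $d_i$. Let $P$ be a weight lattice, with linearly independent simple roots $\alpha_i$ and with coroots $h_i$. We identify $\N[I]$ with the positive root cone and put $(\alpha_i,\lambda)=d_i\langle h_i,\lambda\rangle$. The element $K_i\in U$ acts in weight $\lambda$ by $q^{(\alpha_i,\lambda)}$.

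For $i\neq j$ choose $Q_{ij}(s,t)=Q_{ji}(t,s)\in\kk[s,t]$, homogeneous for $\deg s=2d_i$, $\deg t=2d_j$, in which $s^{-a_{ij}}$ has a nonzero coefficient. Let $R=\bigoplus_\beta R(\beta)$ be the associated graded quiver Hecke algebra \cite{KL09,KL11,Ro08}. It has an idempotent $e(y)$ for each word $y$ in $I$, dots $x_r$ and crossings $\psi_r$. We draw $e(z)Re(y)$ with $y$ at the bottom, and write $|y|\in\N[I]$ for the content of $y$.

Modules are graded left modules. We put $P(y)=Re(y)$ and denote induction by $\circ$.

\subsubsection{}\label{sec:basis}

After a choice of reduced words, the elements $\psi_\sigma x^ne(y)$ form a basis of $R$. Call a set $\Sigma$ of permutations \emph{closed} if it is stable under going down in the Bruhat order. The span $R_\Sigma$ of the basis elements with $\sigma\in\Sigma$ is then independent of the choice and is stable under dots. It is stable under left (right) multiplication by $\psi_r$ if $\Sigma$ is stable under left (right) multiplication by $s_r$. Any lower bound on a number
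$$\#\{r\le s\mid\sigma(r)\le t\}$$
defines a closed set.

For a set $Y$ of positions, let $\sigma_Y$ be the shuffle which takes the first $\#Y$ positions to $Y$, and put $\psi_Y=\psi_{\sigma_Y}$. The $\psi_Y$ form a basis of $R$ as a right module over the corresponding parabolic subalgebra.

\subsubsection{}\label{sec:loc}

The polynomial representation identifies the localization of $e(z)Re(y)$ at all nonzero polynomials in the dots with a sum $\bigoplus_\sigma K\sigma$. Here $K$ is the field of rational functions, and multiplication is that of a skew group algebra. We have
$$\psi_\sigma=\zeta_\sigma\sigma+\text{lower terms}.$$
The coefficient $\zeta_\sigma$ is the product, over the pairs of strands which cross, of a nonzero rational function of their two dots which depends only on their colours. If every strand of a group $a$ crosses every strand of a group $b$ starting to its right, we write $\zeta(a,b)$ for the corresponding product.

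The intertwiner $\varphi_r$ is $\psi_r$ on strands of distinct colours and $\pm(x_r-x_{r+1})\psi_r+1$ on strands of the same colour. It exchanges $x_r$ and $x_{r+1}$. Its square is $Q_{ij}(x_r,x_{r+1})$ in the first case and $1$ in the second.

\subsection{Linear categories}

Our references are \cite[4.4, 4.8]{Lu17} and \cite[Chapter 1]{GR17}.

\subsubsection{}\label{sec:cat}

Let $\Cat$ be the $\infty$-category of presentable stable $\infty$-categories which are linear over the derived category of graded $\kk$-vector spaces. Its morphisms are the continuous (colimit preserving) linear functors, and its tensor product is denoted $\boxtimes$. We write $H(v',v)$ for the sum of the spaces of morphisms $v'\to v$ over all homological and grading shifts. Grading shifts are omitted unless they are the point of a statement.

For graded algebras $A,B$ with enough idempotents we have $D(A)\boxtimes D(B)=D(A\otimes B)$, and continuous functors are given by complexes of bimodules. For bimodules which are flat on the right, composition is the ordinary tensor product and the spaces of isomorphisms are discrete. Hence a system of isomorphisms between tensor products of such bimodules which is coherent in the ordinary sense is coherent in $\Cat$.

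\subsubsection{}

Modules over an algebra in $\Cat$ have relative tensor products, generated under colimits by the pure tensors. We call a morphism of modules an \emph{equivariant} functor. Its right adjoint is lax equivariant. If this adjoint is continuous and its structure maps are invertible, we say that the adjunction is equivariant. Equivariant functors, natural transformations, triangles and adjunctions are preserved by base change.

\subsection{2-representations}\label{sec:2rep}

\subsubsection{}

Let $\U=\prod_{\lambda\in P}D(R)$, and write $1_\lambda u$ for an object $u$ of the factor $\lambda$. This is an algebra in $\Cat$. For $u\in D(R(\beta))$, the product of $1_\lambda u$ and $1_{\lambda'}u'$ is $1_\lambda(u\circ u')$ if $\lambda'=\lambda-\beta$, and is zero otherwise.

A \emph{Borel 2-representation} is a right $\U$-module $V$ in $\Cat$. It is a product of weight categories $V_\lambda$. We write functors on the right: $vy$ is the action of $P(y)$ on $v$, and $vF_i$ that of $P(i)$. The right adjoints are denoted $vE^y$ and $vE_i$.

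We say that $V$ is \emph{admissible} if
\begin{enumerate}
\item $V$ is compactly generated and the $F_i$ preserve compact objects;
\item $V$ is \emph{bounded}, i.e.\ its weights lie in finitely many cones $\lambda-\N[I]$;
\item the dot $x$ is nilpotent on $vF_i$ for every compact $v$ and every $i$.
\end{enumerate}
By (1) the functors $E_i$ are continuous.

\subsubsection{}\label{sec:integrable}

Let $\eta:v\to vF_iE_i$ and $\varepsilon:vE_iF_i\to v$ be the adjunction maps. Let $\sigma_{ji}:vE_jF_i\to vF_iE_j$ be adjoint to
$$vE_jF_iF_j\xrightarrow{\psi}vE_jF_jF_i\xrightarrow{\varepsilon}vF_i.$$
An admissible $V$ is \emph{integrable} if $\sigma_{ji}$ is invertible for $i\ne j$ and if, for $v\in V_\lambda$ and $n=\langle h_i,\lambda\rangle$, the following maps are invertible:
\begin{align*}
(\sigma_{ii},\eta,x\eta,\dots,x^{n-1}\eta)&:vE_iF_i\oplus v^{\oplus n}\to vF_iE_i &&(n\ge0),\\
(\sigma_{ii},\varepsilon,\varepsilon x,\dots,\varepsilon x^{-n-1})&:vE_iF_i\to vF_iE_i\oplus v^{\oplus -n} &&(n\le0).
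\end{align*}

These are Rouquier's relations \cite{Ro08}. By Brundan's theorem \cite{Br16} they give a 2-functor from the 2-category of Khovanov and Lauda \cite{KL10} to the homotopy 2-category of $\Cat$. In particular $E_i$ is then also left adjoint to $F_i$, up to a grading shift.

\subsubsection{Examples}\label{sec:ex}

An additive graded category with a weight decomposition and a quiver Hecke action gives a Borel 2-representation on the derived category of its modules. For the cyclotomic quotient $R^\lambda$ we get $V(\lambda)=D(R^\lambda)$, which is integrable \cite{KK12,We17}.

The \emph{free} module $\MM_\nu=1_\nu\U$ satisfies (1) and (2). Every object $w\in W_\nu$ defines an equivariant functor $\MM_\nu\to W$ with $1\mapsto w$.

The \emph{trivial} module $\one$ is $D(\kk)$, placed in weight zero, with $F_i=0$.

\section{Categories and functors from barred diagrams}\label{sec:operad}

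\subsection{The categories $\T_n$}

\subsubsection{}

A \emph{barred word} $\bz=z_1|\cdots|z_n$ consists of $n\geq1$ words, called \emph{blocks}, and of $n$ \emph{labels} $\lambda_1,\dots,\lambda_n\in P$. We picture a bar labelled $\lambda_k$ in front of the $k$-th block. The underlying word is $z=z_1\cdots z_n$. The \emph{type} of $\bz$ is $\vm=(\lambda_k-|z_k|)_k$ and its \emph{weight} is $\sum\mu_k$.

We write $\vm'\ge\vm$ if the weights agree and $\sum_{l\le k}(\mu_l-\mu'_l)\in\N[I]$ for all $k$. Moving a letter to the left across a bar increases the type.

\subsubsection{}

Define an algebra $A_n$ with one idempotent for each barred word with $n$ blocks. If $\bz',\bz$ have different labels then $e(\bz')A_ne(\bz)=0$. Otherwise this space is $e(z')R_\Sigma e(z)$, where $\Sigma$ is the closed set of permutations which take no strand to a block of higher index.

These spaces are closed under multiplication. Indeed, suppose there is a single bar between blocks, with $s$ strands to its left at the bottom and $t\ge s$ at the top. The space is then $R_tR_s$, where $R_s$ is the parabolic subalgebra preserving the first $s$ strands, and $R_rR_tR_s=R_rR_s$ for $r\ge t\ge s$. In general we take the intersection over the bars.

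The algebra $A_n$ is generated by the dots, the crossings inside a block, and the elements $\pi$ which move the first letter of a block to the end of the preceding one. The image of $\pi$ in $R$ is an idempotent $e(z)$.

Put $f(\bz)=\sum_k(|z_1\cdots z_{k-1}|,\lambda_k)$. We grade $e(\bz')A_ne(\bz)$ by adding $f(\bz')-f(\bz)$ to the degree in $R$. Thus a strand of colour $i$ crossing the $k$-th bar contributes $(\alpha_i,\lambda_k)$.

\subsubsection{}

Set $\T_n=D(A_n)$, so that $\T_1=\U$ as a category. We write $P(\bz)=A_ne(\bz)$, and $M(\bz)=e(\bz)M$ for a module $M$.

\subsection{The insertion functors}

\subsubsection{}

Let $1\le k\le m$. Let $\ba$ be a barred word with $n$ blocks and labels $\nu_l$, and let $\bb$ be one with $m$ blocks and labels $\lambda_l$. Assume that the weight of $\ba$ is $\lambda_k$. Put
$$\ba\circ_k\bb=b_1|\cdots|b_{k-1}|a_1|\cdots|a_{n-1}|a_nb_k|b_{k+1}|\cdots|b_m,$$
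with $\lambda_k$ replaced by $\nu_1,\dots,\nu_n$ in the list of labels.

Let $\bz$ have the same labels as $\ba\circ_k\bb$ and consider $e(z)Re(ab)$. Notice that at the bottom all the strands of $a$ stand to the left of those of $b$. Let $\Sigma_0$ be the set of permutations for which some strand of $a$ ends in a block of index $<k$. Let $\Sigma$ be the set of the remaining permutations for which no strand ends in a block of higher index than the one it occupies in $\ba\circ_k\bb$.

The set $\Sigma_0$ is closed. Outside $\Sigma_0$, membership in $\Sigma$ is equivalent to the following lower bounds:
\begin{itemize}
\item for $l<k$, the first $l$ blocks of $\bz$ receive at least as many strands of $ab_1\cdots b_l$ as $b_1\cdots b_l$ has letters;
\item the first $k+l-1$ blocks receive all the strands of $a_1\cdots a_l$;
\item for $l\ge k$, the first $l+n-1$ blocks receive all the strands of $ab_1\cdots b_l$.
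\end{itemize}
Hence $\Sigma_0\cup\Sigma$ is closed too. Define
$$S(\bz;\ba,\bb)=e(z)\big(R_{\Sigma_0\cup\Sigma}/R_{\Sigma_0}\big)e(ab).$$

\subsubsection{}

Both closed sets are stable under permutations inside the blocks of $\bz$, $\ba$ and $\bb$. Both can only grow when we multiply by $\pi$ on either side. By \ref{sec:basis}, the sum $S$ of these spaces is therefore an $(A_{m+n-1},A_n\otimes A_m)$-bimodule. We grade it by adding
$$f(\bz)-f(\ba)-f(\bb)-\textstyle\sum_{l>k}(|a|,\lambda_l)$$
to the degree in $R$. The last term depends only on the labels, so this is a bimodule grading.

For an $A_n$-module $N$ and an $A_m$-module $M$ put
$$N\circ_kM=S\otimes_{A_n\otimes A_m}(N\otimes M).$$
For $m=n=1$ this is the product of $\U$.

Let $g\in S(\ba\circ_k\bb;\ba,\bb)$ be the shuffle which takes $a$ across $b_{<k}=b_1\cdots b_{k-1}$. It has degree zero: its degree in $R$ is $-(|a|,|b_{<k}|)$, whereas $\sum\nu_l-\lambda_k=|a|$ gives
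$$f(\ba\circ_k\bb)-f(\ba)-f(\bb)=(|a|,|b_{<k}|)+\textstyle\sum_{l>k}(|a|,\lambda_l).$$

\begin{prop}\label{prop:ins}
\textup{(1)} There is a natural decomposition
$$(N\circ_kM)(\bz)=\bigoplus_Y\psi_Y\big(N(\bz_Y)\otimes M(\bz/Y)\big).$$
Here $Y$ runs over the sets of letters in the blocks $k,\dots,k+n-1$ of $\bz$. The barred word $\bz_Y$ consists of these $n$ blocks with only the letters of $Y$ retained. The barred word $\bz/Y$ is obtained from $\bz$ by deleting $Y$ and merging these blocks into one, labelled by the weight of $\bz_Y$. In particular $S$ is flat on the right and $\circ_k$ is exact.

\textup{(2)} The module $P(\ba)\circ_kP(\bb)$ is generated by $g$.
\end{prop}

Write a permutation as $\sigma_Y(\sigma'\times\sigma'')$. It lies outside $\Sigma_0$ if and only if $Y$ misses the first $k-1$ blocks. It lies in $\Sigma$ if and only if $Y$ is as in (1) and $\sigma',\sigma''$ are allowed in $A_n,A_m$. So (1) follows from \ref{sec:basis}.

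In a permutation from $\Sigma$, every strand of $a$ crosses every strand of $b_{<k}$. The permutation is therefore a reduced product of one allowed in $A_{m+n-1}$ with that of $g$. Moreover dots slide through $g$ modulo $R_{\Sigma_0}$. This proves (2).

\subsection{Functor isomorphisms}

By Proposition \ref{prop:ins}(2), any iterated insertion of modules $P(\ba)$ is cyclic. It is generated by the corresponding iterate of $g$, which we call its \emph{distinguished generator}.

\begin{prop}\label{prop:operad}
Let $N$ be an $A_n$-module. There are unique natural isomorphisms
\begin{enumerate}
\item $(L\circ_lN)\circ_kM\cong L\circ_{k+l-1}(N\circ_kM)$,
\item $N'\circ_{k'+n-1}(N\circ_kM)\cong N\circ_k(N'\circ_{k'}M)$ for $k<k'$,
\end{enumerate}
which preserve distinguished generators. With these isomorphisms and the unit of $\U$, the categories $\T_n$ form a nonsymmetric operad in $\Cat$.
\end{prop}

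It suffices to construct the isomorphisms naturally for
$$L=P(\mathbf c),\qquad N=P(\ba),\qquad N'=P(\ba'),\qquad M=P(\bb).$$
By Proposition \ref{prop:ins}(1), the modules in question are filtered by free modules over the dots. So they embed in their localizations \ref{sec:loc}.

After localization, the decomposition of Proposition \ref{prop:ins}(1) holds with $\sigma_Y$ in place of $\psi_Y$. A permutation then acts by permuting letters, and it kills the summand $Y$ if it carries a letter of $Y$ to a block of index $<k$. Hence the two sides of (1), or of (2), become the same sum over the divisions of the letters of $\bz$ into three sets, with the same action. This identification is natural in all three arguments.

It remains to compare generators. The element $g$ is $\zeta(a,b_{<k})$ times a permutation, since its lower terms lie in $\Sigma_0$. On both sides of (1) the distinguished generator thus has the coefficient
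$$\zeta(c,a_{<l})\,\zeta(c,b_{<k})\,\zeta(a,b_{<k}).$$
In (2) the coefficient on the left is $\zeta(a',a)$ times the one on the right. This factor is symmetric in the strands of $a$ and in those of $a'$, so dividing by it is a natural automorphism of the localization. In both cases we get a natural isomorphism of localizations which matches the distinguished generators. It therefore matches the modules they generate.

The unit isomorphisms are evident. Two isomorphisms of cyclic modules which agree on a generator are equal, so every coherence diagram commutes. We conclude by \ref{sec:cat}.

\subsubsection{Definition}\label{sec:def}

In particular $\T_n$ is a $(\U^{\boxtimes n},\U)$-bimodule. The $n$ left actions $u\circ_kM$ are the \emph{input} actions. The right action $Mu=M\circ_1u$ is the \emph{output} action; on $P(\bz)$ it appends letters to the last block. For Borel 2-representations $V_1,\dots,V_n$ we define
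$$V_1\otimes\cdots\otimes V_n=(V_1\boxtimes\cdots\boxtimes V_n)\otimes_{\U^{\boxtimes n}}\T_n.$$
The output action makes this a Borel 2-representation. It is functorial in each $V_k$.

\subsection{The functors $\gr$, $\Delta$, $\nabla$}

\subsubsection{}

The diagrams which cross no bar form a subalgebra $A_1^{\otimes n}\subset A_n$. It is also the quotient of $A_n$ by the elements $\pi$. Let $\gr:\T_n\to\U^{\boxtimes n}$ be restriction and let $\Delta:\U^{\boxtimes n}\to\T_n$ be inflation.

By Proposition \ref{prop:ins}(1), the $k$-th input action is induction in the $k$-th block, and it preserves types. So $\gr$ and $\Delta$ are equivariant for the input actions. They induce functors
$$\gr:V_1\otimes\cdots\otimes V_n\rightleftarrows V_1\boxtimes\cdots\boxtimes V_n:\Delta,\qquad\gr\Delta=\Id.$$
The components of type $\vm$ are denoted $\gr_\vm,\Delta_\vm$. Let $\nabla$ be the right adjoint of $\gr$, so that
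$$H(\Delta m',\nabla m)=H(m',m).$$

\begin{lem}\label{lem:sod}
\textup{(1)} Each $\Delta_\vm$ is fully faithful. There are no nonzero maps from its image to that of $\Delta_{\vm'}$ unless $\vm'\ge\vm$. The images generate $V_1\otimes\cdots\otimes V_n$ under colimits.

\textup{(2)} If the $V_k$ are bounded, every object $Z$ of a fixed weight has a natural finite filtration with subquotients $\Delta\gr_\vm Z$, in which the greater types are the subobjects.

\textup{(3)} In the same situation, let $m$ have type $\vm$. Then $\gr_\vm\nabla m=m$, and $\gr_{\vm'}\nabla m=0$ unless $\vm'\le\vm$. Every $Z$ of a fixed weight has a natural finite filtration by objects of the form $\nabla m$, and this filtration is continuous in $Z$ if $\nabla$ is continuous.
\end{lem}

Let $L$ be an upward closed set of types. The components of type in $L$ form a submodule of any $A_n$-module. Taking this submodule is right adjoint to the inclusion of the subcategory $\T_L$ of modules supported on $L$. If $\vm$ is the least element of $L$, then $\gr_\vm$ is left adjoint to $\Delta_\vm$ on $\T_L$. These adjunctions, and the triangles comparing different $L$, are equivariant for the input actions, so they survive base change.

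Each $P(\bz)$ is a finite extension of modules in the image of $\Delta$. This gives (1). In the bounded case only finitely many types occur in each weight, whence (2).

The first assertion of (3) follows from (1), (2) and adjunction. For the second, choose a linear order refining $\le$. Replace $Z$ by the fibre of $Z\to\nabla\gr_\vm Z$, successively for $\vm$ in decreasing order.

\subsubsection{}\label{sec:ev}

For an $A_2$-module $M$ with a fixed second label and a word $u$, let $M(u)=\ev_uM$ be the $A_1$-module $z\mapsto M(z|u)$. The functor $\ev_u$ has the left adjoint $P_u(X)=X\circ_1P(\emptyset|u)$, because $P_u(P(z))=P(z|u)$. By Proposition \ref{prop:ins}(1) this adjunction is equivariant for the first input action. The elements $\pi$ give equivariant maps
$$\pi:M(ju)F_j\to M(u).$$
We also let $ME^u$ be the $A_2$-module $z_1|z_2\mapsto M(z_1|z_2u)$.

\begin{lem}\label{lem:mackey}
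Let $M$ be an $A_2$-module. The following are natural in $M$ and equivariant for the first input action. The sequence in \textup{(1)} is equivariant for both input actions.
\begin{enumerate}
\item
An exact sequence
$$0\to(\gr M)(1\boxtimes F_i)\xrightarrow{\iota}\gr(MF_i)\to(\gr M)(F_i\boxtimes1)\to0.$$
On a component of $\gr M$ of type $(\mu,\nu)$, the degrees of the last term are raised by $(\alpha_i,\nu)$.
\item
A surjection $(MF_i)E^u\to(ME^u)F_i$. Its kernel is filtered by the modules $ME^{u'}\otimes\kk[x]$, where $u'$ is obtained from $u$ by deleting one letter $i$.
\item
A decomposition $(MF_i)(j)=M(j)F_i\oplus\delta_{ij}M(\emptyset)\otimes\kk[x]$.
\item
For an $A_1$-module $X$, a finite filtration of $(X\circ_2M)(u)$ with subquotients $X(u_Y)\otimes M(u\setminus Y)$, where $Y$ runs over the sets of letters of $u$.
\end{enumerate}
\end{lem}

Apply Proposition \ref{prop:ins}(1). In (1)--(3), sort the summands by the position at which the new strand ends. In (4), sort them by $Y$. Dots and crossings which preserve the relevant groups of positions act triangularly for the Bruhat order on shuffles, and this gives the filtrations. In (1) the new strand reaches the first block by crossing the second block and the bar, which accounts for the degree. In (3) the summand $M(j)F_i$ is generated by the diagram in which the new strand crosses $j$ and then the bar. It is a submodule because the action on the first block does not involve the strand $j$.

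In every case a subquotient is identified with the stated module by one recipe. We apply to the distinguished generator the diagram which takes the new strands straight to their final positions. The isomorphisms of Proposition \ref{prop:operad} are linear over the diagram algebra and preserve generators. So they respect this recipe, which proves equivariance.

The map $\iota$ is defined in the same way for any number of blocks, with $F_i$ acting on the last one. It preserves distinguished generators, hence it is compatible with insertion.

\subsection{Composition is an equivalence}

Let $\gr':\T_{n+1}\to\T_1\boxtimes\T_n$ be restriction to the diagrams which do not cross the second bar, and let $\nabla'$ be its right adjoint. For $n=1$ these are $\gr$ and $\nabla$. Proposition \ref{prop:ins}(1) gives
$$\gr'(N\circ_2M)=N\circ_2\gr M$$
for $N\in\T_n$ and $M\in\T_2$, where on the right $N$ acts on the second factor.

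\begin{lem}\label{lem:second}
The functor $\nabla'$ is exact and continuous. For an $A_1$-module $X$ and an $A_n$-module $N$, the resulting map
$$N\circ_2\nabla(X\boxtimes1)\to\nabla'(X\boxtimes N)$$
is an isomorphism.
\end{lem}

Let $\bz=z_0|z_1|\cdots|z_n$. For a set $Y$ of letters of $z_1\cdots z_n$, let $\theta_Y$ be the inverse shuffle which moves all the other letters into the first block. The $\theta_Y$ give a decomposition
$$\gr'P(\bz)=\bigoplus_YP(z\setminus Y)\boxtimes P(\bz_Y).$$
This module is finitely generated and projective, so $\nabla'$ is exact and continuous. Moreover
$$\nabla'(X\boxtimes N)(\bz)=\bigoplus_YX(z\setminus Y)\otimes N(\bz_Y).$$
In particular $\nabla(X\boxtimes1)$ is $X$ with the bar forgotten. By Proposition \ref{prop:ins}(1), the component at $\bz$ of the source of our map is the same sum.

We may assume that $X$ and $N$ each have fixed labels and a fixed content. The matrix entry from $Y$ to $Y'$ is given by $\theta_{Y'}\psi_Y$ modulo $R_{\Sigma_0}$. The only shuffle which survives in this quotient is the longest one, $\sigma_{\max}$. The diagram $\theta_{Y'}\psi_Y$ has
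$$\ell(\sigma_{\max})-\ell(\sigma_{Y'})+\ell(\sigma_Y)$$
crossings. So the entry vanishes if $\ell(\sigma_Y)<\ell(\sigma_{Y'})$. If the two lengths are equal, it vanishes unless the diagram is a reduced expression of $\sigma_{\max}$. This happens exactly when $Y=Y'$, and the entry is then the identity. The matrix is therefore unitriangular.

\begin{prop}\label{prop:nabla}
Let $V$ be compactly generated, with the $F_i$ preserving compact objects. For every $W$ the functor $\nabla:V\boxtimes W\to V\otimes W$ is continuous. It commutes with the functors induced by equivariant functors $W\to W'$.
\end{prop}

By base change it suffices to show that the adjunction $\gr\dashv\nabla$ on $V\otimes\U$ is equivariant for the second input action. For $V=\U$ this follows from Lemma \ref{lem:second} with $n=1$, applied to $N$ and to $u\circ N$.

In general let $v'\in V$ be compact and let $\phi:\U\to V$ be the functor $u\mapsto v'u$. Its right adjoint $\phi^R$ is continuous. Let $\rho:V\otimes\U\to\T_2$ be the right adjoint of $\phi\otimes\Id$. Suppose that $G:\T_2\to\T_1$ is equivariant for the first input action, with base change $G_V$. There is then a natural map
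$$G\rho\to\phi^RG_V.$$
It is invertible for $G=\ev_u$, since $\phi\otimes\Id$ commutes with the left adjoint $P_u$. Hence the functors $\rho$ are continuous and, as $v'$ varies, jointly conservative.

By Lemma \ref{lem:mackey}(4) the map is also invertible for $G=\ev_u(X\circ_2-)$. So $\rho$ commutes with the second input action. Finally $\rho\nabla=\nabla(\phi^R\boxtimes\Id)$, since $\phi\otimes\Id$ commutes with $\gr$. This reduces both assertions to the case $V=\U$.

\begin{prop}\label{prop:comp}
The functor $\Phi:\T_n\otimes_\U\T_m\to\T_{m+n-1}$ induced by $\circ_k$ is an equivalence if $k=1$, and if $k=m=2$.
\end{prop}

Let $k=1$ and let $\bb$ be a barred word with $m-1$ blocks. As in \ref{sec:ev}, evaluation $\ev_\bb$ of the last $m-1$ blocks at $\bb$ has the equivariant left adjoint $P_\bb=-\circ_1P(\emptyset|\bb)$. By base change we get adjoint functors between $\T_n$ and the source of $\Phi$, and the images of the $P_\bb$ generate this source. The same formulas give adjoint functors between $\T_n$ and $\T_{m+n-1}$.

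The functor $\Phi$ commutes with $P_\bb$ by construction. The induced map $N\circ_1\ev_\bb M\to\ev_\bb(N\circ_1M)$ is invertible by Proposition \ref{prop:ins}(1), so $\Phi$ commutes with $\ev_\bb$ as well. Hence $\Phi$ is fully faithful. Its image contains all the $P(\bz)$.

Let $k=m=2$. The source is $\U\otimes\T_n$, and we may fix all labels so that both factors are bounded. We have $\gr'\Phi=\gr$. By Proposition \ref{prop:nabla} and Lemma \ref{lem:second}, the induced map $\Phi\nabla\to\nabla'$ is invertible. Therefore
$$H(Z,\nabla m)=H(\gr Z,m)=H(\Phi Z,\Phi\nabla m).$$
By Lemma \ref{lem:sod}(3), $\Phi$ is fully faithful. The same argument with the types of $\T_1\boxtimes\T_n$ shows that each object of $\T_{n+1}$ with fixed labels and weight is a finite extension of objects $\nabla'm$. So $\Phi$ is essentially surjective.

\section{Tensor products of integrable 2-representations}\label{sec:tensor}

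In the first two subsections $V$ is admissible and $\MM=\MM_\nu$ is a free module. The choice of $\nu$ affects only gradings.

\subsection{The functor $\FK_i$}

\subsubsection{}

By base change from \ref{sec:ev}, an object $Z\in V\otimes\MM$ has components $Z(u)\in V$ which determine whether it is zero. The maps $\pi$ have adjoints $Z(ju)\to Z(u)E_j$. Put
$$\partial_jZ(u)=\Fib\big(Z(ju)\to Z(u)E_j\big).$$
By induction on the length of $u$, a morphism is invertible if it is so on $Z(\emptyset)$ and on all the $\partial_jZ(u)$.

\subsubsection{}\label{sec:hat}

For $m\in V\boxtimes\MM$ and $v'\in V$ we have
$$H\big(v',(\nabla m)(u)\big)=H(\gr P_uv',m).$$
The object $\gr P_uv'$ is the result of letting $v'$ act on $\gr P(\emptyset|u)$. The latter is the sum of the restrictions of $P(u)$ to all the subalgebras $R(\beta)\otimes R(\gamma)$. We need two cases.

(1) Put $\hat v=\nabla(v\boxtimes1)$. Then $\hat v(u)=vE^u$ and $\partial_j\hat v=0$. Conversely, if all the $\partial_jZ$ vanish then $Z$ is the object attached in this way to $Z(\emptyset)$.

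(2) Let $m\in V\boxtimes D(R(\alpha_i))$, that is, let $m$ be an object of $V$ with an action of the dot $x'$ of the second block. Then
$$(\nabla m)(\emptyset)=0,\qquad\partial_j(\nabla m)(u)=\delta_{ij}\,mE^u.$$
Indeed, the restriction of $P(ju)$ to $R\otimes R(\alpha_i)$ contains $P(j)$ induced with the restriction of $P(u)$. The quotient is zero if $j\ne i$. If $j=i$ it is $P(u)\otimes\kk[x']$, generated by the diagram $\psi'$ which takes the first strand to the last position. The identification of $\partial_i(\nabla m)(u)$ is obtained by applying $\psi'$ and then moving the letters of $u$ across the bar.

\subsubsection{}\label{sec:K}

Let $N_i(v)$ be the fibre of the adjunction map $\hat vF_i\to\widehat{vF_i}$. It satisfies $N_i(v)(\emptyset)=0$. Put
$$\FK_{ji}v=N_i(v)(j)=\partial_j(\hat vF_i)(\emptyset),\qquad\FK_i=\FK_{ii}.$$
These functors are continuous. The object $\FK_iv$ has two commuting dots: the dot $x$ of the functor $F_i$, and the dot $x'$ of the second block.

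Write $v[x]=v\otimes\kk[x]$. Lemma \ref{lem:mackey}(1) gives a triangle
$$v[x]\xrightarrow{\iota}(\hat vF_i)(i)\to vE_iF_i.$$
On the first term $x=x'$. The last term vanishes when $x$ is inverted, since dots are nilpotent on compact objects. We obtain a natural map, linear over both dots,
$$t:\FK_iv\to(\hat vF_i)(i)\to(\hat vF_i)(i)[x^{-1}]=v[x^{\pm1}].$$

\begin{lem}\label{lem:crit}
$V$ is integrable if and only if $\FK_{ji}=0$ for $j\ne i$ and, for $v\in V_\lambda$ and $n=\langle h_i,\lambda\rangle$, the map $t$ induces an isomorphism
$$\FK_iv\to v[x^{\pm1}]\big/x^{n-1}v[x^{-1}].$$
\end{lem}

By Lemma \ref{lem:mackey}(3), $\FK_{ji}v$ is the fibre of a map
$$vE_jF_i\oplus\delta_{ij}v[x]\to vF_iE_j$$
which moves the strand $j$ across the bar. On the first summand it is $\sigma_{ji}$, and on $vx^r$ it is $x^r\eta$. This settles the case $j\ne i$.

Let $j=i$, and test against compact objects. Sliding the dot through the crossing shows that $x$ acts on an element $h$ of the first summand by $h\mapsto xh\pm\varepsilon(h)$. So the localization map is the inclusion on $v[x]$, and on the first summand it is
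$$h\mapsto\pm\sum_{r\ge0}\varepsilon(x^rh)\,x^{-r-1}.$$
The condition of the lemma says that
$$vE_iF_i\oplus v[x]\to vF_iE_i\oplus\bigoplus_{r\ge n}vx^r$$
is invertible. Cancelling the summands $vx^r$ with $r\ge\max(n,0)$ leaves the map of \ref{sec:integrable}, up to signs.

\subsubsection{Monic lattices}\label{sec:monic}

Let $H$ be a graded vector space. A $\kk[x]$-linear map $L\to H[x^{\pm1}]$ is \emph{monic of degree $n$} if it induces a bijection
$$L\to H[x^{\pm1}]\big/x^{n-1}H[x^{-1}].$$
By triangularity, this holds if and only if $L$ is free on elements with images $x^nh+(\text{lower powers of }x)$, where $h$ runs over a basis of $H$. Consequently the tensor product over $\kk[x]$ of monic maps of degrees $n,n'$ is monic of degree $n+n'$.

The condition of Lemma \ref{lem:crit} says that $H(v',\FK_iv)\to H(v',v)[x^{\pm1}]$ is monic of degree $n$ for all compact $v'$. If it holds, the summand $vx^n$ gives a natural map $v\to\FK_iv$, and this extends to a natural isomorphism $v[x']\cong\FK_iv$.

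\subsection{The action of $F_i$ on coinduced objects}

\begin{prop}\label{prop:key}
If $V$ is integrable, the adjunction map $N_i(v)\to\nabla\FK_iv$ is an isomorphism. Thus there is a natural triangle, linear over the dot of $F_i$,
$$\nabla\FK_iv\to\hat vF_i\to\widehat{vF_i}.$$
\end{prop}

The proof takes the rest of this subsection. Let $v\in V_\lambda$, and put $Z=\hat vF_i$ and $N=N_i(v)$. Both sides vanish at the empty word, so we have to compare the objects $\partial_j(-)(u)$.

\subsubsection{Reduction to one map}\label{sec:red}

We have $\partial_jN=\partial_jZ$. By \ref{sec:hat}(1), $\hat vE^u=\widehat{vE^u}$. Lemma \ref{lem:mackey}(2) therefore gives a map $ZE^u\to\widehat{vE^u}F_i$ whose fibre is killed by $\partial_j$. Hence
$$\partial_jN(u)=\FK_{ji}(vE^u).$$
For $j\ne i$ this vanishes, and so does $\partial_j(\nabla\FK_iv)(u)$ by \ref{sec:hat}(2). For $j=i$ we are left with a map
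$$c:\FK_i(vE^u)\to(\FK_iv)E^u.$$
It is obtained by applying $\psi'$ to $N(iu)$ and then moving $u$ across the bar.

Fix a compact object $v'$ and put $H=H(v'u,v)$. Applying $H(v',-)$ to the source and the target of $c$, we get two modules with maps $t_1,t_2$ to $H[x^{\pm1}]$. By integrability these maps are monic of degrees
$$n_1=\langle h_i,\lambda+|u|\rangle,\qquad n_2=\langle h_i,\lambda\rangle.$$
Let $y_r$ be the dot on the $r$-th letter $u_r$ of $u$. It acts nilpotently on $H$.

\begin{lem}\label{lem:xi}
We have $t_2c=\xi\,t_1$, where
$$\xi=\pm\prod_{u_r\ne i}Q_{iu_r}(x,y_r)\prod_{u_r=i}(x-y_r)^{-2}.$$
\end{lem}

The sum $\mathbf H=\bigoplus_yH(v'y,v)$ over all words is an $R$-module with nilpotent dots. By Lemma \ref{lem:mackey}(1),
$$L=\bigoplus_yH(v',Z(y))[x^{-1}]=\mathbf H\circ\kk[x^{\pm1}]$$
as $R$-modules. The induced module is filtered by the position at which the new strand ends. Hence it is the direct sum of subspaces $L_r$ on which the $r$-th dot is invertible and the other dots are locally nilpotent. For the word $ui$, the summand $L_r$ with $r$ last is $H[x^{\pm1}]$.

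Consider the component of $L$ at the word $iu$, and the map $\pi$ which moves its first letter across the bar. This map kills $L_1$, because the dot of $v'F_i$ is nilpotent. The sum of the other $L_r$ is the subspace where the new strand does not end in the first position. There $\pi$ is induced by the corresponding map for $\hat v$, so it is injective. Thus $L_1$ is the kernel of $\pi$.

Let $z\in H(v',\partial_iN(u))$. Its image in $L$ lies in $L_1$. By the construction in \ref{sec:red}, $t_1(z)$ is the coefficient of this image at the shuffle which takes the new strand to the first position.

Let $\varphi$ be the product of intertwiners along this shuffle. For $h\in H[x^{\pm1}]$, the element $\varphi h$ lies in $L_1$, and its coefficient is $\pm\prod_{u_r=i}(x-y_r)\,h$. An element of $L_1$ is determined by this coefficient. So the image of $z$ is $\varphi h$ with
$$h=\pm\prod_{u_r=i}(x-y_r)^{-1}t_1(z).$$

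Now apply $\psi'$, one crossing at a time. On $L_r$, the crossing $\psi_r$ equals $\varphi_r$ if the colours differ. If they agree, it equals $\pm(x_r-x_{r+1})^{-1}\varphi_r$ plus a term which stays in $L_r$. The later crossings leave such a term in $L_r$, and it is killed when $u$ is moved across the bar. So only the intertwiners contribute. Their squares are given in \ref{sec:loc}, and the formula follows.

\subsubsection{Proof of Proposition \ref{prop:key}}

The $y_r$ are nilpotent and the $Q_{ij}$ are homogeneous. Hence $\xi$ is a nonzero scalar times $x^{n_2-n_1}$ times an element of $1+x^{-1}\kk[y][x^{-1}]$ which is invertible on $H[x^{-1}]$. It therefore induces a bijection
$$H[x^{\pm1}]\big/x^{n_1-1}H[x^{-1}]\to H[x^{\pm1}]\big/x^{n_2-1}H[x^{-1}].$$
Since $t_1$ and $t_2$ are monic of degrees $n_1$ and $n_2$, Lemma \ref{lem:xi} shows that $c$ is bijective on $H(v',-)$. As $v'$ was an arbitrary compact object, $c$ is invertible.

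\subsection{Main theorems}\label{sec:main}

\begin{thm}\label{thm:monoidal}
Insertion induces natural equivariant equivalences
$$(V_1\otimes V_2)\otimes V_3\xrightarrow{\ \sim\ }V_1\otimes V_2\otimes V_3\xleftarrow{\ \sim\ }V_1\otimes(V_2\otimes V_3).$$
The resulting associator satisfies the pentagon axiom, and $\one$ is a unit. Thus $\otimes$ makes the homotopy category of Borel 2-representations monoidal.
\end{thm}

The two functors are base changes of those of Proposition \ref{prop:comp}.

Each of the five bracketings of four factors maps to $V_1\otimes V_2\otimes V_3\otimes V_4$ by insertion. Each of these maps is a composite of insertions at the first input and insertions at the second input of $\T_2$, so it is an equivalence. By Proposition \ref{prop:operad}, the five associators commute with these maps. This is the pentagon axiom.

Consider the functor $M\mapsto M(-|\emptyset)$ on $\T_2$. By Proposition \ref{prop:ins}(1) it commutes with the first input action and with the output action, and it carries the second input action to the trivial one. It gives an equivariant functor $V\otimes\one\to V$. Only one type occurs in each weight of $V\otimes\one$, so this is an equivalence by Lemma \ref{lem:sod}(1). In the same way $M\mapsto M(\emptyset|-)$ gives $\one\otimes V\cong V$. In the presence of the pentagon, such equivalences can be normalized to satisfy the triangle axiom \cite{Ko08}.

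\subsubsection{}

For admissible $V$, let $\bG(V)$ be the Grothendieck group of its compact objects. It is a $\Z[q,q^{-1}]$-module, in which $q^{-1}$ raises degrees by one.

\begin{thm}\label{thm:K}
Let $V,W$ be admissible. Then $V\otimes W$ is admissible. In each weight, its compact objects have a finite semiorthogonal decomposition into the compact objects of the categories $V_\mu\boxtimes W_\nu$. There is a natural triangle
$$\Delta\big(m(F_i\boxtimes1)\big)\to\Delta(m)F_i\to\Delta\big(m(1\boxtimes F_i)\big).$$
Under the isomorphism $\Delta:\bG(V\boxtimes W)\to\bG(V\otimes W)$, the functor $F_i$ acts by $F_i\otimes K_i^{-1}+1\otimes F_i$.
\end{thm}

By Proposition \ref{prop:nabla}, $\nabla$ is continuous, so $\gr$ preserves compact objects. Since $H(\Delta m',\nabla m)=H(m',m)$, the right adjoint of $\Delta_\vm$ extracts the subquotient of type $\vm$ from the filtration of Lemma \ref{lem:sod}(3). It is therefore continuous, and $\Delta$ preserves compact objects too. Compact generation and the semiorthogonal decomposition now follow from Lemma \ref{lem:sod}.

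Lemma \ref{lem:mackey}(1) computes $\gr(\Delta(m)F_i)$, including the grading shift, and Lemma \ref{lem:sod}(2) turns this into the triangle. The dot acts on the triangle, and on its outer terms it acts through the dots of $V$ and $W$. So $F_i$ preserves compact objects and the dot is nilpotent on them. Boundedness is clear.

\begin{thm}\label{thm:int}
If $V$ and $W$ are integrable, so is $V\otimes W$. Moreover
$$\FK_i\nabla(v\boxtimes w)\cong\nabla\big(\FK_iv\otimes_{\kk[x]}\FK_iw\big).$$
\end{thm}

Put $X=V\otimes W$, which is admissible by Theorem \ref{thm:K}. The conditions of Lemma \ref{lem:crit} concern continuous functors. By Lemma \ref{lem:sod}(3) it suffices to check them on $\nabla(v\boxtimes w)$, for $v\in V_\mu$ and $w\in W_\nu$.

Use Theorem \ref{thm:monoidal} to identify
$$X\otimes\MM=V\otimes W\otimes\MM=V\otimes(W\otimes\MM).$$
In either bracketing, the functor $\gr$ for three factors is the composite of two binary ones. The same is then true of its right adjoint $\nabla_3$. So the object $Z=\nabla_3(v\boxtimes w\boxtimes1)F_i$ has two descriptions:
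$$\widehat{\nabla(v\boxtimes w)}\,F_i=Z=\nabla(v\boxtimes\hat w)F_i.$$

The object $\hat w$ defines an equivariant functor from a free module to $W\otimes\MM$. Tensor it with $V$ and apply it to the triangle of Proposition \ref{prop:key}. By Proposition \ref{prop:nabla} we obtain a triangle
$$\nabla\big(\FK_iv\otimes_{\kk[x]}\hat wF_i\big)\to Z\to\nabla(vF_i\boxtimes\hat w).$$
Here the dot $x'$ of $\FK_iv$ is identified with the dot of $F_i$. Now apply Proposition \ref{prop:key} to $\hat wF_i$, and put $m=\FK_iv\otimes_{\kk[x]}\FK_iw$. We find that $Z$ is an iterated extension, beginning with the subobject, of
$$\nabla_3m,\qquad\nabla_3\big((\FK_iv\otimes_{\kk[x]}wF_i)\boxtimes1\big),\qquad\nabla_3(vF_i\boxtimes w\boxtimes1).$$

Read this in $X\otimes\MM$. The last two objects are killed by every $\partial_j$, by \ref{sec:hat}(1). The first is of the kind considered in \ref{sec:hat}(2). Therefore
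$$\FK_{ji}\nabla(v\boxtimes w)=\delta_{ij}\nabla m.$$

It remains to compute $t:\nabla m\to\nabla(v\boxtimes w)[x^{\pm1}]$. The objects $m$ and $v\boxtimes w$ have the same type $(\mu,\nu)$. By Lemma \ref{lem:sod}(3), $t$ is $\nabla$ of its component of this type. Let $Z_0$ be the component of $\gr Z$ of type $(\mu,\nu)$ in the first two factors and with the word $i$ in the third. Then this component of $t$ is
$$m\to Z_0\to Z_0[x^{-1}]\xleftarrow[\ \sim\ ]{\iota}(v\boxtimes w)[x^{\pm1}].$$

We compute it in $V\otimes(W\otimes\MM)$. There the map $\iota$ for three factors is the composite of the maps $\iota$ for $(V,W\otimes\MM)$ and for $(W,\MM)$. The first of our two triangles is the image of the triangle for $V$ under an equivariant functor in the second factor. So on the component where $V$ has weight $\mu$ it contributes
$$t\otimes\Id:\FK_iv\otimes_{\kk[x]}\hat wF_i\to v\boxtimes\hat wF_i[x^{-1}].$$
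The second triangle contributes, by definition, the map $t$ for $W$. The composite is thus $t\otimes_{\kk[x]}t$.

Let $v'\in V$ and $w'\in W$ be compact. By \ref{sec:monic}, $H(v',\FK_iv)$ is free over its dot. Hence
$$H(v'\boxtimes w',m)=H(v',\FK_iv)\otimes_{\kk[x]}H(w',\FK_iw),$$
and $t\otimes t$ is monic of degree $\langle h_i,\mu\rangle+\langle h_i,\nu\rangle$. So $m$ maps isomorphically to the quotient of $(v\boxtimes w)[x^{\pm1}]$ prescribed by Lemma \ref{lem:crit}. Applying the continuous functor $\nabla$ completes the proof.

\begin{cor}\label{cor:E}
If $V,W$ are integrable, then $\Delta(m)E_i$ is naturally an extension of the objects $\Delta(m(E_i\boxtimes1))$ and $\Delta(m(1\boxtimes E_i))$.
\end{cor}

By Propositions \ref{prop:key} and \ref{prop:nabla}, and the isomorphism $\FK_iv\cong v[x']$ of \ref{sec:monic}, there is a natural triangle
$$\nabla\big(m(1\boxtimes F_i)\big)\to\nabla(m)F_i\to\nabla\big(m(F_i\boxtimes1)\big).$$
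Its outer terms have different types. So the composite of $\nabla$, $F_i$ and the right adjoint of $\Delta$ is the sum of $F_i\boxtimes1$ and $1\boxtimes F_i$.

By Theorem \ref{thm:int} and \ref{sec:integrable}, $E_i$ is left adjoint to $F_i$ on $V$, $W$ and $V\otimes W$. Passing to left adjoints gives
$$\gr(\Delta(m)E_i)=m(E_i\boxtimes1)\oplus m(1\boxtimes E_i).$$
We conclude by Lemma \ref{lem:sod}(2).

\subsection{Examples}

\subsubsection{Quantum $sl_2$}

Let $V=W=V(\varpi)$ categorify the two-dimensional module, with highest weight object $1$. In weight zero, $V\otimes W$ is generated by
$$P_1=\Delta(1F\boxtimes1),\qquad P_2=\Delta(1\boxtimes1)F.$$
The spaces $H(P_1,P_1)$ and $H(P_1,P_2)$ are one-dimensional by Theorem \ref{thm:K}, and so is $H(P_2,P_1)$ by Corollary \ref{cor:E}. Theorem \ref{thm:int} gives $H(P_2,P_2)=\kk[x]/(x^2)$. We obtain the five-dimensional algebra of the principal block of category $\mathcal O$ for $sl_2$.

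The dot is zero on both factors but not on $P_2$. So the action on a tensor product depends on the homotopies in the factors, and the derived tensor product in \ref{sec:def} is needed.

\subsubsection{Finite-dimensional algebras}

Suppose that $V$ and $W$ come from additive graded 2-representations whose weight categories are the projective modules over split finite-dimensional algebras, and whose weights are bounded above. The dots are nilpotent for degree reasons, so Theorem \ref{thm:int} applies. In this case $\bG(V\boxtimes W)=\bG(V)\otimes\bG(W)$. On an integrable module the $F_i$ and the weights determine the $E_i$. Hence $\bG(V\otimes W)$ is the tensor product of $U$-modules after extension of scalars to $\mathbb Q(q)$.

\subsection{Abelian categorification}

\subsubsection{}

Assume that $\kk$ is algebraically closed. Let $\lambda_1,\dots,\lambda_n$ be dominant weights, and put
$$X=V(\lambda_1)\otimes\cdots\otimes V(\lambda_n),\qquad B=R^{\lambda_1}\otimes\cdots\otimes R^{\lambda_n}.$$
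Then $X$ is integrable and $\Delta$ is a functor $D(B)\to X$. Write $B_\vm$ for the summand of $B$ of type $\vm$. Theorem \ref{thm:K} and Corollary \ref{cor:E} give, by induction on $n$:
\begin{itemize}
\item[$(*)$] $\Delta(M)F_i$ and $\Delta(M)E_i$ are iterated extensions of the $n$ objects obtained by applying $F_i$, respectively $E_i$, to one factor of $M$ and then applying $\Delta$.
\end{itemize}

\subsubsection{}

We recall the theorem of Losev and Webster \cite{LW15}. Let $\CC$ be an abelian category with a categorical action for the polynomials $Q_{ij}$, whose weight categories are module categories of finite-dimensional algebras. Suppose that $\CC$ is standardly stratified by the poset of types, with strata $B_\vm$-mod. This means two things.
\begin{itemize}
\item The quotient functors $\CC_{\le\vm}\to B_\vm$-mod have exact left adjoints $\Delta$.
\item For an indecomposable projective $B_\vm$-module $M$, the projective cover of $\Delta(M)$ has a kernel filtered by objects of the same form and of greater type.
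\end{itemize}
Suppose also that $(*)$ holds. Then $\CC$ is equivalent, compatibly with the action, to the category of finite-dimensional modules over Webster's algebra $T^{\lambda_1,\dots,\lambda_n}$. Gradings play no part in this statement.

\begin{thm}\label{thm:web}
There is a graded algebra $A$, finite-dimensional in each weight, such that $X\cong D(A)$ and $E_i,F_i$ are exact on $A$-modules. After forgetting the grading, $A$-mod is equivalent to $T^{\lambda_1,\dots,\lambda_n}$-mod, compatibly with the categorical actions.
\end{thm}

For a sequence of words $\vy=(y_1,\dots,y_n)$ define compact objects recursively by
$$P_{y_1}=1y_1,\qquad P_\vy=\Delta(P_{y_1,\dots,y_{n-1}}\boxtimes1)\,y_n,$$
where $1$ denotes highest weight objects. Put $\Delta_\vy=\Delta(1y_1\boxtimes\cdots\boxtimes1y_n)$. By the triangle of Theorem \ref{thm:K}, $P_\vy$ maps to $\Delta_\vy$, and the fibre is filtered by objects $\Delta_{\vy'}$ of greater type. Hence the $P_\vy$ generate $X$.

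We claim that $H(P_\vy,\Delta M)$ is finite-dimensional and lies in homological degree zero, for every finite-dimensional $B$-module $M$. By adjunction and $(*)$ we may assume that $y_n$ is empty. In a product of two factors, the type whose second entry is $\lambda_n$ is the greatest one in its weight. On this type $\Delta$ is left adjoint to $\gr$. So the claim follows by induction on $n$.

Consequently the endomorphism algebra of $\bigoplus P_\vy$ lies in homological degree zero. Let $A$ be its opposite. Then $X\cong D(A)$, and $\Delta$ is an exact functor from $B$-modules to $A$-modules. The functor $F_i$ preserves the $P_\vy$, so it is right exact and $E_i$ is exact. Since $F_i$ is also right adjoint to $E_i$, it is exact as well. Both functors preserve compact objects, hence finite-dimensional modules.

Let $\CC_{\le\vm}$ consist of the finite-dimensional modules which receive no nonzero map from any $P_\vy$ of type $\not\le\vm$. By Lemma \ref{lem:sod}(1) it contains $\Delta(M)$ for $M$ of type $\vm$. Every simple module is a quotient of some $\Delta_\vy$, and so acquires a well defined type.

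Let $\vy$ have type $\vm$. The kernel of $P_\vy\to\Delta_\vy$ is filtered by quotients of projectives of greater type. So $\Delta_\vy$ is the largest quotient of $P_\vy$ in $\CC_{\le\vm}$, and it is projective there. Since $\Delta_\vm$ is fully faithful, the quotient of $\CC_{\le\vm}$ by the simples of smaller type is $B_\vm$-mod. The left adjoint of the quotient functor is $\Delta$, which is exact. Finally, the filtrations of Lemma \ref{lem:sod}(2) are natural, so they pass to the indecomposable summands of the $P_\vy$.

Thus $A$-mod is standardly stratified and satisfies $(*)$. These properties persist when the grading is forgotten, and the theorem of Losev and Webster applies.

\end{document}
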